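# The two-dimensional Fermi polaron at arbitrary mass: stability and the weak-coupling expansion to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an impurity coupled by point interactions to a two-dimensional ideal Fermi gas. For every mass ratio $M>0$ we prove that the ground state energy has an asymptotic expansion to all orders in the inverse logarithm of the ratio of Fermi energy to binding energy, uniformly in the volume. We compute three coefficients and the exact leading error of Chevy's polaron energy. We also prove a lower bound independent of the particle number for every $M>0$, which answers a question of Griesemer and Linden.

## 1. Introduction and results

### 1.1 The model

Let $\mathbb T=(\mathbb R/L\mathbb Z)^2$. Momentum sums run over $(2\pi/L)\mathbb Z^2$, and $a_k$ annihilates the plane wave $L^{-1}e^{ikx}$ in the fermionic Fock space $\mathcal F$ over $L^2(\mathbb T)$. The impurity has position $y$, momentum $p=-i\nabla_y$, and $M$ times the mass of a fermion. Write $E_B=-b<0$ for the two-body binding energy and set $m=1+1/M$. On $L^2(\mathbb T)\otimes\mathcal F$ define

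$$
H_\Lambda=\frac{p^2}{M}+\sum_k k^2a_k^*a_k-g_\Lambda V_\Lambda^*V_\Lambda,
$$

$$
V_\Lambda=\frac1L\sum_{k^2\le\Lambda}e^{iky}a_k,\qquad
\frac1{g_\Lambda}=\frac1{L^2}\sum_{k^2\le\Lambda}\frac1{mk^2+b}.
$$

On the $N$-fermion sector, $H_\Lambda$ converges in the strong resolvent sense, as $\Lambda\to\infty$ through the integers, to a self-adjoint operator $H^{(N)}$ ([GL2]; see [M, Proposition 1.1]). For a Fermi energy $\mu$, put

$$
N(\mu)=\#\{k:k^2\le\mu\},\qquad E_0=\sum_{k^2\le\mu}k^2,\qquad E=\inf\sigma\big(H^{(N(\mu))}\big).
$$

Chevy's polaron energy $e_{\rm P}<0$ [C] is the lowest solution of

$$
e_{\rm P}=-\frac1{L^2}\sum_{q^2\le\mu}\frac1{G(q,-q^2-e_{\rm P})},\tag{1.1}
$$

where

$$
G(q,\tau)=\frac1{L^2}\sum_k\Big(\frac1{mk^2+b}-\frac{\mathbf 1(k^2>\mu)}{(q-k)^2/M+k^2+\tau}\Big).
$$

### 1.2 Previous results

Griesemer and Linden [GL2] proved that $E\le E_0+e_{\rm P}$. Mitrouskas [M] (we quote Theorem 1.2 of the arXiv version) proved that, for $M>1.225$, $L^2b\ge1$ and $\mu/b$ large,

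$$
|E-E_0-e_{\rm P}|\le C\,\frac{|e_{\rm P}|}{\log(\mu/b)}.\tag{1.2}
$$

Since $e_{\rm P}\sim-m\mu/\log(\mu/b)$, this determines the leading term of $E-E_0$, but not the second. The case $M=\infty$ was treated in [LM].

The mass restriction comes from [GL1], where the model in the plane is shown to be bounded below uniformly in $N$ for $M>1.225$. Stability for smaller masses is stated as an open problem in [GL1] and in [M, Remark 1.6]. The lower bound given in [GL1] for general $M$ is exponential in $N$.

Formal expansions in the inverse logarithm go back at least to Bloom [B]. For the related repulsive two-component gas, an upper bound through second order was recently proved in [HSS].

### 1.3 New results

Our expansion parameter is $1/\ell$, where

$$
\ell=\log\frac\mu b+2\sum_{j\in\mathbb Z^2\setminus\{0\}}K_0\big(|j|L\sqrt{b/m}\big)\tag{1.3}
$$

and $K_0$ is the modified Bessel function. The sum is positive, is bounded for $L^2b\ge1$, and vanishes as $L\to\infty$. For $0\le t\le1$ set

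$$
\nu=\frac{M-1}{M+1},\qquad \gamma(t)=\sqrt{(1-t)(1-\nu^2t)},\qquad \beta(t)=\int_0^t\frac{du}{\gamma(u)},
$$

$$
f(t)=\log m+2\log\frac{\sqrt{1-t}+\sqrt{1-\nu^2t}}2 .
$$

**Theorem 1 (expansion to all orders).** Let $M>0$. There are real numbers $c_1,c_2,\dots$, depending only on $M$, with the following property. For every $n\geq1$ there is $C_n=C_n(M)$ such that

$$
\Big|E-E_0-\mu\sum_{i=1}^n\frac{c_i}{\ell^i}\Big|\le \frac{C_n\,\mu}{\ell^{n+1}}
\qquad\text{whenever } L^2b\ge1,\ \ \mu/b\ge C_n .
$$

The first coefficients are

$$
c_1=-m,\qquad c_2=m\Big(\frac{M+1}{M-1}\log M-\log(1+M)-1\Big),
$$

$$
c_3=m\int_0^1\Big(\frac{\beta(t)^2}{t^2}-f(t)^2\Big)dt,
$$

where $c_2$ is defined by continuity at $M=1$.

**Theorem 2 (the error of Chevy's energy).** Let $M>0$. Uniformly for $L^2b\ge1$, as $\mu/b\to\infty$,

$$
E-E_0-e_{\rm P}=-\kappa(M)\,\frac{\mu}{\ell^{3}}+O\Big(\frac{\mu}{\ell^{7/2}}\Big),
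$$

where

$$
\kappa(M)=m^3\log(1+M)-m\int_0^1\frac{\beta(t)^2}{t^2}\,dt>0 .
$$

Thus (1.2) holds for all masses with the logarithm squared, and this power is optimal. For equal masses the integrals are elementary:

$$
c_1=-2,\quad c_2=2-2\log2,\quad c_3=12-12\log2-2\log^22,\quad \kappa=8-8\log2 .
$$

**Theorem 3 (stability for every mass).** Let $M>0$.

(a) The Hamiltonian in the plane considered in [GL1] is bounded below by $-e^{12m}b$, for every $N$.

(b) There is $C=C(M)$ such that on the torus, for all $N$, all $\mu\ge0$ and $L^2b\ge1$,

$$
H^{(N)}\ge E_0+\mu\,(N-N(\mu))-\max\{\mu,Cb\}.
$$

We do not claim that the series in Theorem 1 converges.

### 1.4 Method and conventions

Griesemer and Linden [GL1] undo the normal ordering of the exchange term below a fixed momentum threshold. We let the threshold follow the energy of the state. This makes the exchange term bounded uniformly in $N$, and it also gives a volume-independent rate for removing the ultraviolet cutoff (Section 2).

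With ultraviolet cutoff $\Lambda$ and infrared cutoff $\Lambda^{-2}$, we then show that the energy is analytic in a disc of radius $a_\theta\Lambda^{-\theta}$, for every $\theta>0$ (Section 3). We add energy shells one at a time, as in Pizzo's method [P]. The use of symmetry to cancel the dangerous matrix elements is familiar from the spin-boson model [HH, BBKM]; see [BHL] for asymptotic expansions in that setting. Comparing different cutoffs yields Theorem 1 (Sections 4 and 5). Section 6 proves Theorem 2.

Constants $C$ may depend on $M$ and on fixed orders and exponents. They never depend on $L,N,\mu,b$ or the cutoffs. We freely use the scaling that divides all energies by $\lambda$ and multiplies $L$ by $\sqrt\lambda$.

## 2. Stability and the ultraviolet cutoff

### 2.1 Proof of Theorem 3(a)

On the Fock space over $L^2(\mathbb R^2)$ let $H_{\rm f}=\int k^2a_k^*a_k\,dk$ and $P_{\rm f}=\int k\,a_k^*a_k\,dk$. The criterion of [GL1, Section 1 and Appendix] says that the Hamiltonian is at least $-\lambda$, where $\lambda>0$, provided that on the $(N-1)$-particle sector

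$$
\frac\pi m\log\frac{P_{\rm f}^2/(M+1)+H_{\rm f}+\lambda}{b}+X\ge0 .
$$

Here

$$
X=\iint a_l^*\,\frac1{(P_{\rm f}+k+l)^2/M+H_{\rm f}+k^2+l^2+\lambda}\,a_k\,dk\,dl ,
$$

which is bounded on each sector. It suffices to prove $X\ge-12\pi$.

For $j\ge0$ let $\Pi_j=\mathbf 1(4^j\lambda\le H_{\rm f}+\lambda<4^{j+1}\lambda)$, and let $\chi_j$ be the indicator of $\{k^2\le4^{j+1}\lambda\}$. A state in the range of $\Pi_j$ has no fermion outside the support of $\chi_j$. We may therefore insert $\chi_i(l)\chi_j(k)$ in $\Pi_iX\Pi_j$. The anticommutation relations and the pull-through formula then give

$$
\begin{aligned}
\Pi_iX\Pi_j={}&\delta_{ij}\,\Pi_j\int\frac{\chi_j(k)\,dk}{(P_{\rm f}+k)^2/M+H_{\rm f}+k^2+\lambda}\\
&-\Pi_i\,a(\chi_j)\frac1{P_{\rm f}^2/M+H_{\rm f}+\lambda}\,a^*(\chi_i)\,\Pi_j .
\end{aligned}
$$

The first term is nonnegative. Creating a fermion increases $H_{\rm f}$, so the resolvent in the second term may be restricted to $H_{\rm f}+\lambda\ge4^{\max(i,j)}\lambda$. Since $\|a(\chi_j)\|^2=\pi4^{j+1}\lambda$, the second term has norm at most $4\pi\,2^{-|i-j|}$. The Schur test gives

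$$
X\ge-4\pi\sum_{d\in\mathbb Z}2^{-|d|}=-12\pi .\qquad\blacksquare
$$

### 2.2 Lattice sums

For $L\ge1$ and $s\ge0$, comparison of lattice cells with a disc gives

$$
\Big|L^{-2}\#\{k^2\le s\}-\frac s{4\pi}\Big|\le \frac{C(1+\sqrt s)}L.\tag{2.1}
$$

For a finite set $S$ of momenta, the anticommutation relations give

$$
\Big\|L^{-1}\sum_{k\in S}e^{iky}a_k\Big\|^2=L^{-2}\,\#S .
$$

In particular, for $s\ge1$ we have $\|V_s\|\le C\sqrt s$ and $L^{-2}\sum_{k^2>s}|k|^{-3}\le Cs^{-1/2}$. Moreover,

$$
L^{-2}\#\{|k^2-1|\le s\}\le Cs\qquad(s\ge1/L).\tag{2.2}
$$

**Lemma 4.** For $b\le1$ and $L,\Lambda\ge1$,

$$
\frac{4\pi m}{g_\Lambda}=\log\frac{m\Lambda}b+2\sum_{j\ne0}K_0\big(|j|L\sqrt{b/m}\big)+O(b+L^{-1}).
$$

*Proof.* Let $d_\Lambda(b)=g_\Lambda^{-1}-(4\pi m)^{-1}\log(1+m\Lambda/b)$ be the difference between the sum and the corresponding integral. Summation by parts and (2.1) show that $d_\infty(b)$ exists, that $|d_\Lambda(b)-d_\infty(b)|\le C/L$ uniformly in $b>0$, and that $|d_\infty(m)|\le C/L$.

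The function $(mk^2+b)^{-1}-(mk^2+m)^{-1}$ is $O(|k|^{-4})$ and has an exponentially decaying Fourier transform. Poisson summation gives

$$
d_\infty(b)-d_\infty(m)=\frac1{2\pi m}\sum_{j\ne0}\Big(K_0\big(|j|L\sqrt{b/m}\big)-K_0(|j|L)\Big).
$$

Finally, $\sum_{j\neq0}K_0(|j|L)\le C/L$. ∎

### 2.3 A uniform resolvent estimate

In this subsection $0\le\mu\le1$, $b\le1$ and $L\ge1$. Define

$$
T=\sum_{k^2>\mu}(k^2-\mu)a_k^*a_k+\sum_{k^2\le\mu}(\mu-k^2)a_ka_k^*,\tag{2.3}
$$

$$
w=\frac{p^2}M+T+1,\qquad A_\Lambda=w-g_\Lambda V_\Lambda^*V_\Lambda .
$$

On the $N$-fermion sector, $A_\Lambda=H_\Lambda-E_0-\mu(N-N(\mu))+1$.

**Proposition 5.** There is $C_0\geq 1$ such that, if $g_1^{-1}\ge C_0$, then for all $1\le\Lambda\le\Lambda'$,

$$
A_\Lambda\ge C^{-1},\qquad \|A_{\Lambda'}^{-1}-A_\Lambda^{-1}\|\le C\Lambda^{-1/4}.
$$

*Proof.* We use the basis in which the impurity momentum and all occupation numbers are fixed. It diagonalizes $w$. Suppose that $k$ is occupied in a basis state with eigenvalue $w$. Then $k^2\le w$, and $e^{iky}a_k$ maps this state to one with eigenvalue

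$$
w'=(p+k)^2/M+T-k^2+\mu+1\le2mw.\tag{2.4}
$$

For $j\ge0$ let $\Pi_j=\mathbf 1(2^j\le w<2^{j+1})$ and $t_j=2^{j+1}$, and write $\wedge$ for the minimum. Then $V_\Lambda\Pi_j=V_{\Lambda\wedge t_j}\Pi_j$. This operator has norm at most $C2^{j/2}$ and range in $\{w\le2mt_j\}$. Summing over $j$ gives

$$
\|w^{1/4}V_\Lambda w^{-1}\|\le C,\qquad\|(V_{\Lambda'}-V_\Lambda)w^{-1}\|\le C\Lambda^{-1/2}.\tag{2.5}
$$

*Step 1: decomposition.* Consider the Birman–Schwinger operator $\phi_\Lambda=g_\Lambda^{-1}-V_\Lambda w^{-1}V_\Lambda^*$, and in it the term

$$
\Pi_i\,e^{iky}a_k\,w^{-1}a_l^*e^{-ily}\,\Pi_j .
$$

If $k\ne l$, this term vanishes unless $k$ is occupied in the initial state and $l$ in the final state. That forces $k^2\le t_j$ and $l^2\le t_i$. If $k=l$, the term is diagonal in our basis, and the mode $k$ is empty when $k^2>t_j$. Hence $\phi_\Lambda=F_\Lambda-Y_\Lambda$, where

$$
\Pi_iY_\Lambda\Pi_j=\Pi_iV_{\Lambda\wedge t_j}\,w^{-1}\,V^*_{\Lambda\wedge t_i}\Pi_j ,
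$$

and $F_\Lambda$ is the diagonal operator given by

$$
F_\Lambda\Pi_j=\Big(g_{\Lambda\wedge t_j}^{-1}+\frac1{L^2}\sum_{t_j<k^2\le\Lambda}\xi_k\Big)\Pi_j,
$$

$$
\xi_k=\frac1{mk^2+b}-\frac1{(p-k)^2/M+T+k^2+1-\mu}.
$$

*Step 2: invertibility.* For $k^2>t_j$, both denominators in $\xi_k$ are at least $k^2$. On the range of $\Pi_j$ they differ by at most $C\sqrt{t_j}\,|k|$. Thus $\|\xi_k\Pi_j\|\le C\sqrt{t_j}\,|k|^{-3}$, and so $F_\Lambda\ge g_1^{-1}-C$.

By (2.4), the resolvent in $\Pi_iY_\Lambda\Pi_j$ may be restricted to $w\ge2^{\max(i,j)}/(2m)$. Therefore

$$
\|\Pi_iY_\Lambda\Pi_j\|\le C2^{-|i-j|/2}.\tag{2.6}
$$

By the Schur test, $\|Y_\Lambda\|\le C$ and $\|w^{1/4}Y_\Lambda w^{-1/4}\|\le C$. Since $F_\Lambda$ commutes with $w$, a Neumann series shows that, for $C_0$ large,

$$
\phi_\Lambda\ge1,\qquad\|w^{1/4}\phi_\Lambda^{-1}w^{-1/4}\|\le1.\tag{2.7}
$$

Direct multiplication verifies the identity

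$$
A_\Lambda^{-1}=w^{-1}+w^{-1}V_\Lambda^*\,\phi_\Lambda^{-1}\,V_\Lambda w^{-1}.\tag{2.8}
$$

The right side is positive and bounded by $C$, which proves the first assertion.

*Step 3: dependence on the cutoff.* The norm of $(F_{\Lambda'}-F_\Lambda)\Pi_j$ is at most $C(t_j/\Lambda)^{1/2}$ if $t_j\le\Lambda$, and at most $C(1+\log(t_j/\Lambda))$ otherwise. In both cases it is at most $C(t_j/\Lambda)^{1/4}$. As these operators are diagonal,

$$
\|(F_{\Lambda'}-F_\Lambda)w^{-1/4}\|\le C\Lambda^{-1/4}.
$$

The block $\Pi_i(Y_{\Lambda'}-Y_\Lambda)\Pi_j$ vanishes unless $\max(t_i,t_j)>\Lambda$. In that case (2.6) gives

$$
\|\Pi_i(Y_{\Lambda'}-Y_\Lambda)w^{-1/4}\Pi_j\|\le C2^{-|i-j|/2}2^{-j/4}\le C\Lambda^{-1/4}2^{-|i-j|/4}.
$$

Hence $\|(\phi_{\Lambda'}-\phi_\Lambda)w^{-1/4}\|\le C\Lambda^{-1/4}$. By (2.5) and (2.7), the operator

$$
(\phi_{\Lambda'}^{-1}-\phi_\Lambda^{-1})V_\Lambda w^{-1}
=\phi_{\Lambda'}^{-1}\big[(\phi_\Lambda-\phi_{\Lambda'})w^{-1/4}\big]\big[w^{1/4}\phi_\Lambda^{-1}w^{-1/4}\big]\big[w^{1/4}V_\Lambda w^{-1}\big]
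$$

has norm at most $C\Lambda^{-1/4}$. Together with (2.5) and (2.8), this proves the second assertion. ∎

*Proof of Theorem 3(b).* Rescale so that $\max\{\mu,Cb\}=1$, with $C$ large. Then $L\ge1$, and Lemma 4 gives $g_1^{-1}\ge C_0$. Thus $A_\Lambda\ge0$ for all $\Lambda\ge1$, and this bound passes to the strong resolvent limit. ∎

**From now on we rescale so that $\mu=1$.** Put $\mathcal E=E-E_0$, and let $\mathcal E_\Lambda$ be the infimum of the spectrum of $H_\Lambda-E_0$ on the sector $N=N(1)$.

Assume $g_1^{-1}\ge C_0$. Since $A_\Lambda\ge C^{-1}$, strong resolvent convergence identifies the norm limit of $A_\Lambda^{-1}$ on this sector as $(H^{(N)}-E_0+1)^{-1}$. On the same sector, (2.8) gives $\|A_\Lambda^{-1}\|=(1+\mathcal E_\Lambda)^{-1}\ge1$. Proposition 5 therefore implies

$$
|\mathcal E-\mathcal E_\Lambda|\le C\Lambda^{-1/4}.\tag{2.9}
$$

## 3. Analyticity in the presence of cutoffs

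Let $\Lambda\ge2$ and $L\ge\Lambda^2$, and put

$$
S=\{k:\ k^2\le\Lambda,\ |k^2-1|\ge\Lambda^{-2}\}.
$$

On the finite-dimensional Fock space $\mathcal F(S)$, let $T$ be (2.3) restricted to $S$, and define

$$
P_{\rm f}=\sum_{k\in S}k\,a_k^*a_k,\qquad v=\frac1L\sum_{k\in S}a_k,
$$

$$
h(P)=\frac{(P-P_{\rm f})^2}M+T,\qquad \mathsf H(g,P)=h(P)-g\,v^*v\qquad(P\in\mathbb R^2,\ g\in\mathbb C).
$$

Let $\Omega$ be the Fermi sea, in which exactly the modes with $k^2<1$ are occupied. It spans $\ker T$, and $P_{\rm f}\Omega=0$.

**Proposition 6.** For every $\theta>0$ there is $a_\theta>0$, independent of $\Lambda$ and $L$, with the following property. On the disc $|g|<a_\theta\Lambda^{-\theta}$ there is an analytic function $e_{\Lambda,L}$, with $e_{\Lambda,L}(0)=0$ and $|e_{\Lambda,L}|\le\Lambda$, such that:

1. $e_{\Lambda,L}(g)$ is an eigenvalue of $\mathsf H(g,0)$, with an eigenvector that has the same particle number as $\Omega$.
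2. For real $g$, $\mathsf H(g,P)\ge e_{\Lambda,L}(g)$ for all $P\in\mathbb R^2$.

*Proof.* Fix an integer $J\ge3/\theta$ and set

$$
\rho=\Lambda^{-3/J},\qquad\delta_j=\Lambda\rho^j,\qquad S_j=\{k\in S:|k^2-1|\ge\delta_j\}.
$$

Then $S_0=\emptyset$, $S_J=S$ and $\rho\ge\Lambda^{-\theta}$. We write $T_j,v_j,h_j,\mathsf H_j$ for the operators above on $\mathcal F(S_j)$. Call an operator *invariant* if it commutes with the particle number and with the reflection $k\mapsto-k$.

For $|g|<a\rho$ we construct numbers $e_j$ and invertible invariant operators $U_j$ on $\mathcal F(S_j)$. They are analytic in $g$ and **independent of $P$**. With

$$
W_j(P)=U_j^{-1}\big(\mathsf H_j(g,P)-e_j\big)U_j-h_j(P),
$$

they satisfy

$$
|\langle u,W_j(P)u'\rangle|\le \frac{D^j|g|}\rho\,\|h_j(P)^{1/2}u\|\,\|h_j(P)^{1/2}u'\|\tag{3.1}
$$

for all $P,u,u'$, and

$$
\big\|(T_j+\eta)^{-1/2}\,U_j^{-1}v_j^{\#}U_j\,(T_j+\eta)^{-1/2}\big\|\le \frac{D^j}{\sqrt{\rho\eta}}\qquad(0<\eta\le\delta_j).\tag{3.2}
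$$

Here $v_j^\#$ is $v_j$ or $v_j^*$. The constants $C$ below do not depend on $j,J,D$ or $a$. We choose $D\geq1$ larger than these constants, and then $a$ so that $aJD^J$ is sufficiently small.

For $j=0$ take $e_0=0$ and $U_0=1$. Suppose the construction is done at level $j<J$. Put $\delta=\delta_{j+1}$. Until the end of the induction, $T,P_{\rm f},v,h,\mathsf H,\Omega$ refer to $S_{j+1}$. Note that $T\ge\delta$ on $\Omega^\perp$. Write

$$
\omega_P=h(P)+\delta,\qquad Q_0=|\Omega\rangle\langle\Omega| .
$$

*Step 1: adding a shell.* Identify $\mathcal F(S_{j+1})$ with $\mathcal F(S_j)\otimes\mathcal F(S_{j+1}\setminus S_j)$, and mark operators on the second factor with a prime. Then

$$
v=v_j\otimes\sigma'+1\otimes v',\qquad h(P)=h_j(P-P_{\rm f}')+T',
$$

where $\sigma'$ is the fermion parity. By (2.2), $\|v'\|^2\le C\delta_j=C\delta/\rho$.

Put $\widetilde U=U_j\otimes1$. Since $U_j$ does not depend on $P$, we have $\widetilde U^{-1}(\mathsf H(g,P)-e_j)\widetilde U=h(P)+\widetilde W(P)$, with

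$$
\widetilde W(P)=W_j(P-P'_{\rm f})-g\Big(U_j^{-1}v_j^*U_j\otimes\sigma'v'+U_j^{-1}v_jU_j\otimes v'^*\sigma'+1\otimes v'^*v'\Big).
$$

Apply (3.1) in each eigenspace of $P_{\rm f}'$, and apply (3.2) with $\eta=\delta$. Since $T_j+\delta\le\omega_P$, we obtain

$$
\|\omega_P^{-1/2}\widetilde W(P)\omega_P^{-1/2}\|\le\varepsilon:=CD^j|g|/\rho,\tag{3.3}
$$

$$
\|(T+\delta)^{-1/2}\,\widetilde U^{-1}v^\#\widetilde U\,(T+\delta)^{-1/2}\|\le CD^j(\rho\delta)^{-1/2}.\tag{3.4}
$$

By the choice of $a$, the number $\varepsilon$ is as small as we need.

*Step 2: perturbation theory at $P=0$.* For $0<|z|\le\delta/2$ we have $\|\omega_0(h(0)-z)^{-1}\|\le2\delta/|z|$. By (3.3) and a Neumann series, $h(0)+\widetilde W(0)$ has no spectrum in $2\varepsilon\delta<|z|\le\delta/2$. Let $Q$ be its Riesz projection for the circle $|z|=\delta/2$. The same series gives

$$
\|\omega_0^{1/2}(Q-Q_0)\omega_0^{1/2}\|\le16\varepsilon\delta .
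$$

In particular $\|Q-Q_0\|<1$, so $Q$ has rank one. The corresponding eigenvalue $\hat e$ satisfies $|\hat e|\le2\varepsilon\delta$. Both $Q$ and $\hat e$ are analytic in $g$, and $Q$ is invariant. Define

$$
Z=QQ_0+(1-Q)(1-Q_0)=1+(Q-Q_0)(2Q_0-1).
$$

Then $Z$ is invariant and invertible, $QZ=ZQ_0$, and

$$
\|\omega_0^{1/2}(Z-1)\omega_0^{1/2}\|\le16\varepsilon\delta.\tag{3.5}
$$

Set $U=U_{j+1}=\widetilde UZ$ and $e_{j+1}=e_j+\hat e$. Then $W=W_{j+1}$ is given by

$$
W(P)=Z^{-1}\big(h(P)+\widetilde W(P)-\hat e\big)Z-h(P),
$$

and the relation $QZ=ZQ_0$ implies

$$
W(0)Q_0=Q_0W(0)=0.\tag{3.6}
$$

*Step 3: the same $Z$ works for every $P$.* Let $\omega$ be $T+\delta$ or $\omega_P$. It commutes with $\omega_0$, and we claim that

$$
\|\omega\,\omega_0^{-1}\|\;\|(\omega\,\omega_0)^{-1}\|\le8\delta^{-2}.\tag{3.7}
$$

This is clear for $T+\delta$. For $\omega_P$, put $s=\delta+P^2/M$. Using $P_{\rm f}^2+(P-P_{\rm f})^2\ge P^2/2$, we get

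$$
\omega_P\le2\omega_0+\frac{2P^2}M\le\frac{2s}\delta\,\omega_0,\qquad
\omega_P\,\omega_0\ge\frac\delta2(\omega_P+\omega_0)\ge\frac{\delta s}4 ,
$$

which proves (3.7).

By (3.5) and (3.7), $\|\omega^{\pm1/2}(Z-1)\omega^{\mp1/2}\|\le C\varepsilon$. A Neumann series gives the same bound for $Z^{-1}-1$. Hence (3.3) and (3.4) imply

$$
\|\omega_P^{-1/2}W(P)\omega_P^{-1/2}\|\le C\varepsilon\qquad\text{for all }P,\tag{3.8}
$$

$$
\|(T+\delta)^{-1/2}\,U^{-1}v^\#U\,(T+\delta)^{-1/2}\|\le CD^j(\rho\delta)^{-1/2}.\tag{3.9}
$$

*Step 4: recovering (3.1).* We must replace $\omega_P$ by $h(P)$ in (3.8). We have $\omega_P\le2h(P)$ on $\Omega^\perp$, and on the whole space if $P^2\ge M\delta$. So only the matrix elements involving $\Omega$, for $P^2<M\delta$, remain.

Since $U$ is independent of $P$,

$$
W(P)=W(0)-\frac2M\,P\cdot\big(U^{-1}P_{\rm f}U-P_{\rm f}\big).
$$

By (3.6), $W(P)\Omega$ and $W(P)^*\Omega$ are therefore linear in $P$. The bracket is odd under reflection, so $\langle\Omega,W(P)\Omega\rangle=0$.

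Write $P=tP_1$ with $P_1^2=M\delta$ and $0\le t<1$. On $\Omega^\perp$ we have $\omega_{P_1}\le2h(P)+3\delta\le5h(P)$. Also $t\sqrt\delta=\|h(P)^{1/2}\Omega\|$. For $u\perp\Omega$, estimate (3.8) at $P_1$ gives

$$
|\langle u,W(P)\Omega\rangle|=t\,|\langle u,W(P_1)\Omega\rangle|\le C\varepsilon\,\|h(P)^{1/2}u\|\,\|h(P)^{1/2}\Omega\| .
$$

The same argument applies to $W(P)^*$. This proves (3.1) at level $j+1$ if $D$ is large.

*Step 5: recovering (3.2).* The operator $U^{-1}v^\#U$ changes the particle number, so its expectation in $\Omega$ vanishes. For $\eta\le\delta$, the operator $\big((T+\delta)/(T+\eta)\big)^{1/2}$ equals $\sqrt{\delta/\eta}$ on $\Omega$ and is at most $\sqrt2$ on $\Omega^\perp$. Replacing $\delta$ by $\eta$ on the left of (3.9) therefore costs at most a factor $5\sqrt{\delta/\eta}$. This proves (3.2) at level $j+1$ and completes the induction.

*Conclusion.* Put $e_{\Lambda,L}=e_J$ and $a_\theta=a$. The bounds on $\hat e$ give $e_J(0)=0$ and $|e_J|\le CaJD^J\Lambda\le\Lambda$. By (3.1), $U_J\Omega$ is an eigenvector of $\mathsf H(g,0)$ with eigenvalue $e_J$. This is assertion 1, and it shows that $e_J$ is real for real $g$.

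Since $aD^J\le1$, estimate (3.1) also shows that the numerical range of $h(P)+W_J(P)$ lies in $\{\operatorname{Re}z\ge0\}$. So do the eigenvalues of the similar matrix $\mathsf H(g,P)-e_J$. For real $g$ this matrix is self-adjoint, and assertion 2 follows. ∎

**Corollary 7.** If $b\le 1$, $g_1^{-1}\ge C_0$, $\Lambda\geq2$, $L\ge\Lambda^2$ and $g_\Lambda<a_\theta\Lambda^{-\theta}$, then

$$
|\mathcal E-e_{\Lambda,L}(g_\Lambda)|\le C\Lambda^{-1/4}.
$$

*Proof.* Delete the modes outside $S$ from $V_\Lambda$. By (2.2), this changes $V_\Lambda$ by $O(\Lambda^{-1})$ in norm, and hence $A_\Lambda$ by $O(\Lambda^{-1/2})$.

Conjugation with $e^{iyP_{\rm f}}$, the Lee–Low–Pines transformation for the modes in $S$, turns the modified operator $A_\Lambda-1$ into $\mathsf H(g_\Lambda,p)+T_{\rm out}$. Here $T_{\rm out}\ge0$ is the part of (2.3) from the modes outside $S$.

By Proposition 6, this operator is at least $e_{\Lambda,L}(g_\Lambda)$. The value is attained in the sector $N=N(1)$, by taking $p=0$ and the Fermi sea outside $S$. Now use (2.9). ∎

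## 4. Existence of the expansion

Write $e_{\Lambda,L}(g)=\sum_{i\ge1}e^{[i]}_{\Lambda,L}\,g^i$. Since $0$ is a simple eigenvalue of $h(0)$, these are the Rayleigh–Schrödinger coefficients. In particular, they are real and do not depend on $\theta$.

**Lemma 8.** The limits $e^{[i]}_\Lambda=\lim_{L\to\infty}e^{[i]}_{\Lambda,L}$ exist, and

$$
|e^{[i]}_{\Lambda,L}-e^{[i]}_\Lambda|\le C_i\Lambda^{C_i}/L .
$$

*Proof.* Let $R$ be the reduced resolvent of $h(0)$ at $0$. The coefficient $e^{[i]}_{\Lambda,L}$ is a universal polynomial in finitely many numbers of the form

$$
\langle\Omega,v^*v\,R^{s_1}\,v^*v\cdots R^{s_{d-1}}\,v^*v\,\Omega\rangle.\tag{4.1}
$$

We can write $R=\varphi(h(0))$, where $\varphi(t)=\min\{\Lambda^4t,1/t\}$ for $t>0$ and $\varphi(t)=0$ otherwise. The function $\varphi$ is bounded by $\Lambda^2$ and has Lipschitz constant $\Lambda^4$.

Expand each $v^*v$. A vector $a^*_{l_r}a_{k_r}\cdots a^*_{l_1}a_{k_1}\Omega$ is either zero or an eigenvector of $h(0)$ with eigenvalue

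$$
\sum_{j\le r}(l_j^2-k_j^2)+\frac1M\Big(\sum_{j\le r}(l_j-k_j)\Big)^2 .
$$

So each $R$ may be replaced by the value of $\varphi$ at such a polynomial.

Wick's rule now expresses (4.1) as a signed sum of at most $d!$ Riemann sums, each normalized by $L^{-2d}$. Each of the $d$ momenta ranges over one of the sets

$$
S^-=\{k^2\le1-\Lambda^{-2}\},\qquad S^+=\{1+\Lambda^{-2}\le k^2\le\Lambda\}.
$$

The summands, their Lipschitz constants, and the areas and perimeters of $S^\pm$ are bounded by $C_i\Lambda^{C_i}$. Each Riemann sum therefore differs from its integral by at most $C_i\Lambda^{C_i}/L$. ∎

By Cauchy's estimates, $e_\Lambda(g)=\sum_ie_\Lambda^{[i]}g^i$ is the locally uniform limit of $e_{\Lambda,L}$ on each disc of Proposition 6. It is bounded there by $\Lambda$. Define

$$
\Phi_\Lambda(x)=e_\Lambda\Big(\frac{4\pi m\,x}{1+x\log(m\Lambda)}\Big).
$$

This function depends only on $\Lambda$ and $M$.

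**Lemma 9.** For every $\alpha\ge1$ there is $C_\alpha\geq1$ such that

$$
|\mathcal E-\Phi_\Lambda(1/\ell)|\le C_\alpha\Lambda^{-1/4}
$$

whenever $L^2b\ge1$, $\ell\ge C_\alpha$ and $2\le\Lambda\le\ell^\alpha$.

*Proof.* Take $\theta=1/(2\alpha)$, so that the disc of Proposition 6 has radius at least $a_\theta\ell^{-1/2}$. From (1.3) and $L^2b\ge1$,

$$
b+L^{-1}\le Ce^{-\ell/2}.\tag{4.2}
$$

By Lemma 4, $g_\Lambda=\bar g+O(e^{-\ell/2})$, where $\bar g=4\pi m/(\ell+\log(m\Lambda))$. Thus Corollary 7 applies for large $\ell$. It remains to compare $e_{\Lambda,L}(g_\Lambda)$ with $e_\Lambda(\bar g)=\Phi_\Lambda(1/\ell)$.

By Cauchy's estimates, the $i$-th term of either series is at most $\Lambda(C\ell^{-1/2})^i$. The terms with $i>4\alpha$ thus contribute $O(\ell^{-\alpha})$. By Lemma 8 and (4.2), the remaining terms differ by $O(\ell^Ce^{-\ell/2})$. Both errors are $O(\Lambda^{-1})$. ∎

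*Proof of the expansion in Theorem 1.* Fix $n$, put $\alpha=16(n+1)$, and let $\Lambda$ run through $2,4,8,\dots$. Set $r_\Lambda=a'\Lambda^{-1/\alpha}$, with $a'>0$ small depending on $\alpha$ and $M$. Then:

(i) $\Phi_\Lambda$ is analytic and bounded by $\Lambda$ on $|x|\le4r_\Lambda$.

(ii) For $\Lambda\ge4$, the difference $\Psi_\Lambda=\Phi_\Lambda-\Phi_{\Lambda/2}$ satisfies $|\Psi_\Lambda|\le C\Lambda^{-1/4}$ on $[0,r_\Lambda]$.

Statement (i) follows from Proposition 6 with $\theta=1/\alpha$. For (ii), given $x\in(0,r_\Lambda]$, choose $b$ and $L$ with $L^2b=1$ and $\ell=1/x$. Then apply Lemma 9 to $\Lambda$ and to $\Lambda/2$, with the same $\mathcal E$.

Let $\mathsf p$ be the Taylor polynomial of $\Psi_\Lambda$ at $0$ of degree $d=2\log_2\Lambda$. By (i),

$$
|\Psi_\Lambda-\mathsf p|\le2\Lambda\,2^{-d}=2/\Lambda\qquad\text{on }|x|\le2r_\Lambda .
$$

By (ii), $|\mathsf p|\le C\Lambda^{-1/4}$ on $[0,r_\Lambda]$.

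Markov's inequality says that differentiating a polynomial of degree at most $d$ increases its supremum norm on $[0,r]$ by at most the factor $2d^2/r$. Apply it to $\mathsf p$, and apply Cauchy's estimate to $\Psi_\Lambda-\mathsf p$. For $0\le i\le n+1$ this gives

$$
\sup_{[0,r_\Lambda]}|\Psi_\Lambda^{(i)}|\le C\Big(\frac{d^2}{r_\Lambda}\Big)^{n+1}\Lambda^{-1/4}
\le C(\log\Lambda)^{2n+2}\Lambda^{-3/16}\le C\Lambda^{-1/8}.
$$

These bounds are summable over dyadic $\Lambda$, and $r_\Lambda$ is decreasing. Hence the limits

$$
c_i=\lim_{\Lambda\to\infty}\Phi_\Lambda^{(i)}(0)/i!\tag{4.3}
$$

exist for $i\le n$, with error $O(\Lambda^{-1/8})$, and $\sup_{[0,r_\Lambda]}|\Phi_\Lambda^{(n+1)}|\le C$. Formula (4.3) does not involve $n$. Since $\Phi_\Lambda(0)=0$, Taylor's theorem gives

$$
\Big|\Phi_\Lambda(x)-\sum_{i=1}^nc_ix^i\Big|\le C\big(x^{n+1}+\Lambda^{-1/8}\big)\qquad(0\le x\le r_\Lambda).
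$$

Finally, choose a dyadic $\Lambda\in[\ell^{\alpha/2},2\ell^{\alpha/2})$. For large $\ell$ we have $\Lambda\le\ell^\alpha$, $1/\ell\le r_\Lambda$ and $\Lambda^{-1/8}\le\ell^{-n-1}$. Lemma 9 completes the proof. ∎

## 5. The first three coefficients

Write $\int_k=(2\pi)^{-2}\int d^2k$. The energy of a particle $k$, a hole $q$ and the recoiling impurity is

$$
\Delta=k^2-q^2+\frac{(k-q)^2}M=m\big(s-\nu t-(1-\nu)\sqrt{st}\,\cos\vartheta\big),
$$

where $s=k^2>t=q^2$ and $\vartheta$ is the angle between $k$ and $q$. Its averages over $\vartheta$ are

$$
\langle\Delta^{-1}\rangle=\frac1{m\,s\,\gamma(t/s)},\qquad
\langle\Delta^{-2}\rangle=\frac{1-\nu t/s}{m^2s^2\,\gamma(t/s)^3}.\tag{5.1}
$$

An antiderivative of $m\langle\Delta^{-1}\rangle$ in $s$ is $2\log\big(\sqrt{s-t}+\sqrt{s-\nu^2t}\big)$. Direct computation also gives

$$
tf'(t)=1-\frac1{\gamma(t)},\quad f(0)=\log m,\quad f(1)=-\log(1+M),\quad \beta(1)=\frac{\log M}\nu,\tag{5.2}
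$$

with $\beta(1)=2$ when $M=1$.

Split $v=v_++v_-$ according to $S^\pm$. Then

$$
v^*v=\|v_-\Omega\|^2+v_+^*v_+-v_-v_-^*+v_+^*v_-+v_-^*v_+ .
$$

Put $\psi=Rv_+^*v_-\Omega=L^{-2}\sum_{k\in S^+,\,q\in S^-}\Delta^{-1}a_k^*a_q\Omega$. The first three Rayleigh–Schrödinger coefficients are

$$
-\|v_-\Omega\|^2,\qquad-\langle v_+^*v_-\Omega,\psi\rangle,\qquad-\|v_+\psi\|^2+\|v_-^*\psi\|^2 .
$$

Let $L\to\infty$ and write $I(q)=\int_{k\in S^+}\Delta^{-1}$. For fixed $\Lambda$ we obtain

$$
e_\Lambda(g)=-\int_{q\in S^-}\frac g{1-gI(q)}+g^3\int_{k\in S^+}\Big(\int_{q\in S^-}\frac1\Delta\Big)^2+O(g^4).
$$

Define $f_\Lambda(q^2)=\log(m\Lambda)-4\pi mI(q)$. The antiderivative above shows that $f_\Lambda\to f$ uniformly on $[0,1]$. Substituting for $g$, we find, again for fixed $\Lambda$,

$$
\begin{aligned}
\Phi_\Lambda(x)={}&-m\int_0^{1-\Lambda^{-2}}\big(x-f_\Lambda x^2+f_\Lambda^2x^3\big)\,dt\\
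&+(4\pi mx)^3\int_{k\in S^+}\Big(\int_{q\in S^-}\frac1\Delta\Big)^2+O(x^4).
\end{aligned}
$$

From here on, $\int_k$ runs over $k^2>1$ and $\int_q$ over $q^2\le1$. By (5.1), $\int_q\Delta^{-1}=\beta(1/k^2)/(4\pi m)$. By monotone convergence, the coefficient of $x^3$ in the second line tends to

$$
(4\pi m)^3\int_k\Big(\int_q\frac1\Delta\Big)^2=m\int_0^1\frac{\beta(t)^2}{t^2}\,dt.\tag{5.3}
$$

Now (4.3) gives $c_1=-m$, $c_2=m\int_0^1f$ and the stated formula for $c_3$. Integration by parts and (5.2) give $\int_0^1f=\beta(1)-\log(1+M)-1$. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

**Lemma 10.** We have $\int_q\int_k\Delta^{-2}=(4\pi)^{-2}\log(1+M)$. Moreover, for $0<z\le1$,

$$
0\le\int_q\int_k\Big(\frac1{\Delta^2}-\frac1{\Delta(\Delta+z)}\Big)\le C\sqrt z .
$$

*Proof.* Use (5.1), substitute $t=us$, and integrate over $1\le s\le1/u$. This gives

$$
(4\pi)^2\int_q\int_k\frac1{\Delta^2}=\frac1{m^2}\int_0^1\frac{1-\nu u}{\gamma(u)^3}\log\frac1u\,du .
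$$

The derivative of $(1+\nu u)/\gamma(u)$ is $2m^{-2}(1-\nu u)/\gamma(u)^3$. Integrating by parts and using (5.2), we see that the right side equals

$$
\frac12\int_0^1\Big(\frac{1+\nu u}{\gamma(u)}-1\Big)\frac{du}u=\frac{f(0)-f(1)+\nu\beta(1)}2=\log(1+M).
$$

Next, the set $\{(k,q):\Delta\le\tau\}$ has measure at most $C\tau^{5/2}$. Indeed, for $\tau\le1$, both $k$ and $q$ lie within $O(\tau)$ of the unit circle, and $|k-q|\le\sqrt{M\tau}$. For $\tau\ge1$, the bound $k^2\le1+\tau$ suffices.

The integrand in the second assertion is at most $\Delta^{-2}\min\{1,z/\Delta\}$. A dyadic decomposition in $\Delta$ therefore bounds the integral by

$$
C\sum_{j\in\mathbb Z}2^{j/2}\min\{1,2^{-j}z\}\le C\sqrt z .\qquad\blacksquare
$$

*Passing to integrals in the polaron equation.* Let $\ell^{-2}\le z\le1$ and $q^2\le1$. Then

$$
G(q,z-q^2)=\frac1{g_1}+\frac1{L^2}\sum_{k^2>1}\Big(\frac1{mk^2}-\frac1{\Delta+z}\Big)+O(b).
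$$

The summand and its gradients in $k$ and $q$ are $O(z^{-2}|k|^{-3})$. We may thus replace the sum by an integral, with error $O(\ell^4/L)$. The integral is Lipschitz in $q$ with constant $O(\ell^4)$. Lemma 4, (4.2) and (5.1) give

$$
4\pi m\,G(q,z-q^2)=\ell+f(q^2)+u_z(q^2)+O(e^{-\ell/3}),
$$

where

$$
u_z(q^2)=4\pi m\int_k\frac z{\Delta(\Delta+z)} .
$$

The function $f$ is bounded, and $0\le u_z\le C$. For the latter bound, estimate the integrand by $\Delta^{-1}$ for $k^2\le2$ and use (5.1); for $k^2>2$, estimate it by $(k^2-1)^{-2}$. Replacing the $q$-sum by an integral as well, we obtain

$$
\frac1{L^2}\sum_{q^2\le1}\frac1{G(q,z-q^2)}=m\int_0^1\frac{dt}{\ell+f(t)+u_z(t)}+O(e^{-\ell/3}).\tag{6.1}
$$

*Locating the solution.* The right side of (6.1) is $m/\ell+O(\ell^{-2})$. By continuity, for large $\ell$ there is $z\in(\ell^{-2},1)$ at which the left side equals $z$.

Each $G(q,z-q^2)$ is increasing in $z$, and hence positive for all $z\ge\ell^{-2}$. So the left side of (6.1) is decreasing on $[\ell^{-2},\infty)$, and there is no larger solution. By (1.1),

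$$
z=-e_{\rm P}=m/\ell+O(\ell^{-2}).
$$

*Expansion of $e_{\rm P}$.* For this $z$, Lemma 10 yields

$$
\int_0^1u_z\,dt=mz\log(1+M)+O(z^{3/2})=\frac{m^2\log(1+M)}\ell+O(\ell^{-3/2}).
$$

Since $0\le u_z\le C$, it follows that $\int_0^1(f+u_z)^2=\int_0^1f^2+O(\ell^{-1})$. Expanding (6.1), we find

$$
e_{\rm P}=\frac{c_1}\ell+\frac{c_2}{\ell^2}+\frac1{\ell^3}\Big(m^3\log(1+M)-m\int_0^1f^2\,dt\Big)+O(\ell^{-7/2}).
$$

Subtracting this from Theorem 1 with $n=3$ gives the asserted asymptotics.

*Positivity of $\kappa$.* By (5.3), Lemma 10 and $\int_q1=1/(4\pi)$,

$$
\kappa(M)=(4\pi m)^3\int_k\bigg[\Big(\int_q1\Big)\Big(\int_q\frac1{\Delta^2}\Big)-\Big(\int_q\frac1\Delta\Big)^2\bigg].
$$

For each $k$, the function $q\mapsto\Delta$ is not constant, so the bracket is strictly positive by the Cauchy–Schwarz inequality. Hence $\kappa(M)>0$. ∎

## References

[BBKM] V. Bach, M. Ballesteros, M. Könenberg, L. Menrath, *Existence of ground state eigenvalues for the spin-boson model with critical infrared divergence and multiscale analysis*, arXiv:1605.08348.

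[B] P. Bloom, *Two-dimensional Fermi gas*, Phys. Rev. B 12 (1975), 125.

[BHL] G. Bräunlich, D. Hasler, M. Lange, *On asymptotic expansions in spin boson models*, arXiv:1608.06270.

[C] F. Chevy, *Universal phase diagram of a strongly interacting Fermi gas with unbalanced spin populations*, Phys. Rev. A 74 (2006), 063628.

[GL1] M. Griesemer, U. Linden, *Stability of the two-dimensional Fermi polaron*, Lett. Math. Phys. 108 (2018); arXiv:1709.02691.

[GL2] M. Griesemer, U. Linden, *Spectral theory of the Fermi polaron*, Ann. Henri Poincaré 20 (2019).

[HSS] C. Hainzl, F. Saxler, R. Seiringer, *The Huang–Yang formula for a two-dimensional Fermi gas: upper bound*, arXiv:2606.03356.

[HH] D. Hasler, I. Herbst, *Ground states in the spin boson model*, arXiv:1003.5923.

[LM] U. Linden, D. Mitrouskas, *High density limit of the Fermi polaron with infinite mass*, Lett. Math. Phys. 109 (2019).

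[M] D. Mitrouskas, *Weak coupling limit for the ground state energy of the 2D Fermi polaron*, arXiv:2012.09621. Journal version: *The weakly coupled two-dimensional Fermi polaron*, Arch. Ration. Mech. Anal. 249 (2025), article 30.

[P] A. Pizzo, *One-particle (improper) states in Nelson's massless model*, Ann. Henri Poincaré 4 (2003).
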